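# Plexes exist in every large Latin square

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wanless conjectured in 2002 that every Latin square of order $n$ has a $k$-plex for every even $k\le n$, and for every $k\le n$ when $n$ is odd. We prove both statements for large $n$ and all $k$ with $(\log n)^C\le k\le n-(\log n)^C$. It was previously unknown whether every large Latin square has any proper plex. We also show that a square with no $k$-plex for some odd $k$ in this range satisfies Maillet's step-type congruence on almost all of its cells. This determines the number of Latin squares with no odd plex up to a factor $e^{o(n^2)}$.

## 1. Introduction

A *$k$-plex* of a Latin square of order $n$ is a set of cells meeting every row, column and symbol exactly $k$ times. It is *proper* if $0<k<n$. A 1-plex is a *transversal*.

Let $n=2^am$ with $a\ge1$ and $m$ odd, and index rows, columns and symbols by $0,\dots,n-1$. A square $L$ is of *step type* if
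$$\lfloor L_{ij}/m\rfloor\equiv\lfloor i/m\rfloor+\lfloor j/m\rfloor \pmod{2^a}\tag{1}$$
for all $i,j$. Such squares have no transversal (Maillet [10]) and no $k$-plex for any odd $k$ (Wanless [15]). Cavenagh and Wanless [4] showed that many perturbations of them still have no transversal.

Ryser conjectured that every Latin square of odd order has a transversal, and Rodney that every Latin square has a 2-plex. Wanless [15] conjectured that there are always $\lfloor n/2\rfloor$ disjoint 2-plexes. This would give a $k$-plex for every even $k$, and for every $k$ when $n$ is odd.

**Previous results.** These conjectures have been verified for small orders and for special families such as the tables of soluble groups; see [16]. Bowtell and Montgomery [3] proved that almost every Latin square decomposes into transversals. For arbitrary squares, the known results are approximate or allow negative weights:

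- Montgomery [11] proved that there is a partial transversal with $n-1$ cells when $n$ is large.
- Pula [12] proved the analogues of Ryser's and Rodney's conjectures in which cells may receive arbitrary integer weights.

Pula also recorded that it was unknown whether every Latin square has even one proper plex. To our knowledge this has remained open.

**New results.** Call $L$ *nearly of step type* if $n$ is even and, after permuting rows, columns and symbols, (1) fails for at most $n^2/(\log n)^{10}$ cells.

**Theorem 1.** *There are absolute constants $C$ and $n_0$ with the following property. Let $L$ be a Latin square of order $n\ge n_0$, and let $k_1,\dots,k_t\ge(\log n)^C$ be integers with sum at most $n/2$. If $L$ is nearly of step type, assume that every $k_i$ is even. Then $L$ contains pairwise disjoint sets $P_1,\dots,P_t$ such that $P_i$ is a $k_i$-plex.*

The complement of a $k$-plex is an $(n-k)$-plex, so we obtain the following.

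**Corollary 2.** *Let $L$ be a Latin square of sufficiently large order $n$, and let $(\log n)^C\le k\le n-(\log n)^C$.*

1. *If $k$ is even or $n$ is odd, then $L$ has a $k$-plex.*
2. *If $L$ has no $k$-plex, then $L$ is nearly of step type.*
3. *$L$ can be partitioned into at least $n/(\log n)^{C+1}$ nonempty plexes.*

The word "nearly" is necessary. Egan and Wanless [5] constructed squares that have odd plexes, but none with $k<\lfloor n/4\rfloor$.

Cavenagh and Wanless [4] obtained many squares with no odd plex by counting those of step type. We show that this count is asymptotically sharp. We also improve their lower bound $n^{n^{3/2}(1/2-o(1))}$, valid for all even orders, on the number of transversal-free squares. Let $\mathcal L(m)$ be the number of Latin squares of order $m$.

**Theorem 3.** *Let $n=2^am\to\infty$, with $a\ge1$ and $m$ odd. The number of Latin squares of order $n$ with no odd plex is $\mathcal L(m)^{4^a}e^{o(n^2)}$. The number with no transversal is at least $2^{n^2/12-n/2}$.*

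In particular, when $n$ is a power of two, almost all transversal-free squares have an odd plex.

Our method does not reach bounded $k$, so it does not settle the conjectures of Ryser and Rodney.

**Method.** Labelling rows, columns and symbols by real numbers modulo 1 gives a congruence that every plex must satisfy. This is the idea of the Delta lemma [4, 5]. We show that only $O(\log n)$ independent labellings matter, and we average Pula's weights to get a fractional plex satisfying their congruences. We round it by the method of Beck and Fiala [1].

A lattice argument then expresses the rounding error as a small integer combination of a sparse set of cells. Finally, switches reserved in advance turn that combination into actual cells. This last step is a form of absorption. Dual lattices were used to construct regular structures by Kuperberg, Lovett and Peled [7], and approximate algebraic structure in Latin squares is central to [11].

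## 2. Notation and tools

View $L$ as a 3-uniform hypergraph on $V=V_1\cup V_2\cup V_3$ (rows, columns and symbols), with edge set $E$. Two vertices in different classes lie in exactly one edge. Write $E(v)$ for the set of edges at $v$. For $F\subseteq E$, write $\deg_F(v)$ for degrees and $\deg F$ for the maximum degree.

For $x\in\mathbb R^E$ put $\partial x(v)=\sum_{e\ni v}x(e)$. A set $P$ is a $k$-plex exactly when $\partial 1_P=k\mathbf 1$.

A *labelling* is a vector $\theta\in\mathbb R^V$. Put $\theta^*(e)=\sum_{v\in e}\theta(v)$, so that $\langle\theta,\partial x\rangle=\langle\theta^*,x\rangle$, and put $\Sigma\theta=\sum_v\theta(v)$. Write
$$\theta^*=f_\theta+\Delta_\theta,$$
where $f_\theta$ is integer-valued and $\Delta_\theta$ has values in $(-\frac12,\frac12]$.

The symbol $\|\cdot\|$ denotes distance to the nearest integer, and $|\cdot|_1,|\cdot|_\infty$ are the usual norms. For $F\subseteq E$ set
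$$|g|_F=\sum_{e\in F}|g(e)|,\qquad w_F(\theta)=|\Delta_\theta|_F=\sum_{e\in F}\|\theta^*(e)\|.$$

A labelling is *trivial* if, modulo 1, it is constant on each $V_i$ and the three constants sum to zero. Define
$$\rho(\theta)=\min\{|\phi|_1:\theta-\phi\text{ is trivial}\}.$$
Both $\rho$ and $w_F$ are even and subadditive. Also $\rho\le3n/2$ and $w_F\le(\deg F)\rho$.

If $|\theta|_1<1/2$, a minimiser $\phi$ satisfies $\phi^*=\theta^*$, because their difference is integer-valued and smaller than 1 in absolute value. Thus an upper bound for $\rho$, applied to small multiples of a labelling, yields a linear inequality. We call this *linearising*.

Throughout, $n$ is large and
$$\lambda=\lceil\log_2n\rceil,\qquad \varepsilon=\lambda^{-6},\qquad\eta=\lambda^{-20},\qquad q=\lfloor n\lambda^{-10}\rfloor,$$
$$D=2\lambda+1,\qquad J=\lambda+2,\qquad\ell=14J.$$
We write $\tilde O(X)$ for a quantity at most $\lambda^{O(1)}X$. All implied constants are absolute. The exponent $C$ is chosen last, and no implied constant depends on it.

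The letter $Z$ always denotes a vertex set with $|Z|\le\varepsilon n$. Let $E_Z$ be the set of edges *not contained in* $Z$. Then $\deg(E\setminus E_Z)\le\varepsilon n$, so
$$w_E(\theta)\le w_{E_Z}(\theta)+\varepsilon n\rho(\theta).\tag{2}$$
Call $\theta$ *narrow* (for $Z$) if $w_{E_Z}(\theta)\le\eta n$.

We use the following known results. Lattices have full rank, and $\Lambda^*$ denotes the dual lattice.

**Subspace flatness (Reis–Rothvoss [13]).** Let $\Lambda$ have covering radius $\mu$ in a normed space of dimension $N\ge1$. Then for some $j\ge1$ there is a linear map onto $\mathbb R^j$ that takes $\Lambda$ onto $\mathbb Z^j$ and takes the unit ball to a body $Q$ with $\operatorname{vol}(Q)^{1/j}=O(\log^3(2N)/\mu)$.

**Transference (Håstad [6]).** In a $j$-dimensional Euclidean space,
$$\operatorname{dist}(x,\Lambda)\le(6j^2+1)\sup_{0\ne\xi\in\Lambda^*}\|\xi(x)\|/|\xi|.$$
By John's theorem, this holds for any norm and its dual norm, with an extra factor $\sqrt j$.

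**Volumes.** A symmetric convex body $Q\subset\mathbb R^j$ and its polar satisfy $(\operatorname{vol}Q\cdot\operatorname{vol}Q^\circ)^{1/j}\ge c/j$ for an absolute $c>0$ (Bourgain–Milman [2]). A symmetric convex body of volume greater than $4^j$ contains at least $2^j$ integer points (van der Corput).

**Auerbach's lemma.** A finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm 1.

**Symmetrisation and contraction [8, Lemma 6.3 and Theorem 4.12].** Let $\delta_e$ be independent Bernoulli variables with mean $p$, and let $\sigma_e$ be independent uniform signs. If $\psi$ is 1-Lipschitz with $\psi(0)=0$, then for every bounded set $\mathcal A$ of vectors,
$$\mathbb E\sup_{g\in \mathcal A}\Big|\sum_e(\delta_e-p)\psi(g_e)\Big|\le4\,\mathbb E\sup_{g\in\mathcal A}\Big|\sum_e\sigma_e\delta_eg_e\Big|.$$

## 3. Approximate characters

We first show that there are few essentially different labellings with small edge sums.

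**Lemma 4.**

(a) *If $\rho(\theta)\le n/200$, then $\rho(\theta)=O(w_{E_Z}(\theta)/n)$.*

(b) *In any list of $2n^2$ labellings with $w_{E_Z}\le n^2/\lambda^2$, some two satisfy $\rho(\theta-\theta')\le n/200$.*

(c) *If $\theta_1,\dots,\theta_D$ have $w_{E_Z}\le n^2/\lambda^4$, then $\rho(\sum\sigma_i\theta_i)\le n/200$ for some nonzero $\sigma\in\{0,\pm1\}^D$.*

*Proof.* (a) By (2), it suffices to prove $\rho(\theta)=O(w)$, where $w=w_E(\theta)/n$. We may assume $|\theta|_1\le n/200$ and $|\theta|_\infty\le1/2$. At most $n/5$ vertices have $|\theta(v)|>1/40$.

Let $Y=\{v:|\theta(v)|\ge1/10\}$. Each $v\in Y$ lies in at least $4n/5$ edges whose other two labels have absolute value at most $1/40$. Each such edge has $\|\theta^*(e)\|\ge1/20$. Hence $|Y|\le25w$.

Obtain $\phi$ from $\theta$ by setting the labels on $Y$ to zero. Then $|\phi^*|_\infty<1/2$, so $|\phi^*|_E=w_E(\phi)=O(nw)$. Let $\alpha_i$ be the mean of $\phi$ on $V_i$. Averaging over each $E(v)$ gives
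$$\sum_{v\in V_1}|\phi(v)+\alpha_2+\alpha_3|=O(w),$$
and likewise for the other classes. Averaging over $E$ gives $n|\alpha_1+\alpha_2+\alpha_3|=O(w)$. Thus $\rho(\phi)=O(w)$, and so $\rho(\theta)=O(w)$.

(b) Let $\psi$ be the difference of two members of the list. By (2), $w_E(\psi)=O(n^2/\lambda^2)$.

Suppose $|\mathbb E_{v\in V_2}e^{2\pi i\psi(v)}|>1-c$. Then on $V_2$ the labels are, on average, within $O(\sqrt c)$ of a constant modulo 1. Choose a row and a symbol whose edges contribute at most the average amount to $w_E(\psi)$. Their edges match $V_2$ to $V_3$ and to $V_1$. So the same conclusion holds on these classes, with an extra error $o(1)$. The three constants then sum to $O(\sqrt c)+o(1)$ modulo 1. For a small absolute $c$, this gives $\rho(\psi)\le n/200$.

It remains to rule out the case that all these exponential means have modulus at most $1-c$. Choose $h=O(\lambda)$ with $(1-c)^{2h}\le n^{-3}$. Take independent uniform vertices $v_0\in V_1$ and $c_1,\dots,c_{2h}\in V_2$. Define $v_j$ by requiring $e_j=\{v_{j-1},c_j,v_j\}$ to be an edge. Each $e_j$ is uniform in $E$, and
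$$\sum_j(-1)^j\theta(c_j)=\theta(v_0)-\theta(v_{2h})+\sum_j(-1)^j\theta^*(e_j).$$

For each $\theta$ in the list, consider the unit vector $\exp(2\pi i\sum_j(-1)^j\theta(c_j))$ in $L^2$. It is within $o(1)$ of the space of functions of $(v_0,v_{2h})$, which has dimension at most $n^2$. So the squared projections of these vectors onto that space sum to $(2-o(1))n^2$. However, their pairwise inner products have modulus at most $n^{-3}$. Their Gram matrix therefore has norm $1+o(1)$, which bounds the same sum by $(1+o(1))n^2$. This is a contradiction.

(c) Apply (b) to the $2^D\ge2n^2$ subset sums. ∎

The next lemma is where step type enters.

**Lemma 5.** *If $\theta$ is narrow, then either $\|\Sigma\theta\|=O(\eta)$, or $L$ is nearly of step type and $\|\Sigma\theta-\frac12\|=O(\eta)$.*

*Proof.* We may, a bounded number of times, add to $\theta$ a trivial labelling or a vector of $\ell^1$-norm $O(\eta)$. This changes $\Sigma\theta$ by $O(\eta)$ modulo 1 and preserves $w_{E_Z}(\theta)=O(\eta n)$. For the current labelling put $\mu(v)=w_{E_Z\cap E(v)}(\theta)$, so that $\sum_v\mu(v)=O(\eta n)$. Let $\Sigma_i$ be the sum of the labels on $V_i$.

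We use the following observation twice.

$(*)$ *Let $A$ be a finite subgroup of $\mathbb R/\mathbb Z$. If all but $n/4$ labels are within $O(\eta/n)$ of $A$, then we may round every label to $A$.*

Indeed, each vertex $v$ lies in at least $n/2$ edges of $E_Z$ whose other two labels are this close to $A$. Hence $\theta(v)$ is within $2\mu(v)/n+O(\eta/n)$ of $A$. These distances sum to $O(\eta)$.

*Step 1: rounding to multiples of $1/n$.* By Markov's inequality, some edge $e_0=\{v_1,v_2,v_3\}$ disjoint from $Z$ has $\mu(v_i)=O(\eta)$ for each $i$ and $\|\theta^*(e_0)\|=O(\eta/n)$. Subtracting $\theta(v_i)$ throughout $V_i$ is an allowed change, so assume $\theta(v_i)=0$.

For $v\in V_1\setminus Z$, summing over $E(v)$ gives $\|n\theta(v)+\Sigma_2+\Sigma_3\|\le\mu(v)$. Comparison with $v_1$ gives $\|n\theta(v)\|\le\mu(v)+O(\eta)$. The same holds in the other classes. By $(*)$, we may assume that all labels lie in $\frac1n\mathbb Z/\mathbb Z$. We still have $\theta(v_i)=0$ and $\mu(v_i)=O(\eta)$. Each $v\notin Z$ now lies in at most $n\mu(v)$ edges with nonzero sum modulo 1.

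*Step 2: finding a subgroup.* Let $p_i$ be the distribution of the labels on $V_i$, and measure distances by total variation. For $v\in V_1\setminus Z$, the translate of $p_2$ by $\theta(v)$ is within $\mu(v)$ of the reflection of $p_3$. Analogous statements hold for the other classes. Applying them to $v_1,v_2,v_3$ shows that $p_1,p_2,p_3$ are within $O(\eta)$ of one another.

Let $\tau(x)$ be the distance between $p_2$ and its translate by $x$. This function is even and subadditive, and $\tau(\theta(v))\le\mu(v)+O(\eta)$ for $v\in V_1\setminus Z$. Hence, for a large absolute $K$, the set $A_0=\{x:\tau(x)\le K\eta\}$ has $p_i(A_0)\ge0.99$ for each $i$.

If $\tau(x)\le1/2$, then $A_0$ meets $A_0+x$, and so $\tau(x)\le2K\eta$. It follows that $A=\{x:\tau(x)\le1/2\}$ is a subgroup of $\frac1n\mathbb Z/\mathbb Z$. Let $N$ be its order. Use $(*)$ to round all labels to $A$. This alters $O(\eta n)$ labels, since each altered label moves by at least $1/n$. Averaging over translates by $A$ shows that each $p_i$ is now within $O(\eta)$ of uniform on $A$.

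*Step 3: computing the sum.* Write $\theta=b/N$ with $b(v)\in\{0,\dots,N-1\}$, and put $r=n/N$. Define an integer-valued function on $\mathbb Z_N$ by
$$F(x)=|\{v\in V_2:b(v)\le x\}|-r(x+1)\qquad(0\le x<N).$$

For $u,u'\in V_1\setminus Z$, match the edges at $u$ and $u'$ that have the same symbol. This gives a permutation $\pi$ of $V_2$ with
$$\sum_{v\in V_2}\|\theta(v)+\theta(u)-\theta(\pi v)-\theta(u')\|\le\mu(u)+\mu(u').$$
Move each point $b(v)+b(u)$ to $b(\pi v)+b(u')$ along a shortest arc of the cycle $\mathbb Z_N$. By conservation of flow, the net flow from $x$ to $x+1$ equals $F(x-b(u))-F(x-b(u'))$ plus a constant. That constant is the mean flow. The mean absolute flow is at most $\mu(u)+\mu(u')$. Therefore
$$\mathbb E_x|F(x-b(u))-F(x-b(u'))|\le2\mu(u)+2\mu(u').$$

The rows outside $Z$ with $\mu=O(\eta)$ have labels covering more than half of $\mathbb Z_N$, so every residue is a difference of two such labels. Thus $\mathbb E_{x,y}|F(x)-F(y)|=O(\eta)$. Since $F$ is integer-valued, $\|\mathbb EF\|=O(\eta)$. But $\mathbb EF=n-\Sigma_2-r(N+1)/2$. Treating the other classes in the same way, we get
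$$\|\Sigma\theta-3r(N+1)/2\|=O(\eta).$$

This is the first alternative unless $r$ is odd and $N$ is even. In that case $\|\Sigma\theta-\frac12\|=O(\eta)$ and $2^a\mid N$. Reduce $b$ modulo $2^a$, negate it on the symbols, and change $O(\eta n)$ labels to make it exactly equidistributed on each class. After sorting by these labels, (1) fails on at most $O(\eta n^2)+|Z|^2\le n^2/(\log n)^{10}$ cells. ∎

## 4. Short trades and an exceptional set

A *trade* is a vector $z\in\{0,\pm1\}^E$ with $\partial z=0$ and at most $\ell$ nonzero entries. We say that it *contains* the edges in its support.

**Lemma 6.** *Let $e_1,\dots,e_J$ be distinct edges. Let $B\subseteq E$ satisfy $|B|\le n^2/\lambda^2$, and $\deg_B(v)\le n/\lambda^2$ for all $v\in\bigcup e_i$. Then some trade contains at least one $e_i$ and no edge of $B\setminus\{e_1,\dots,e_J\}$.*

*Proof.* Put $e_i^0=e_i$. Independently and uniformly choose edges $e_i^1$, vertices $c_{i,j}\in V_j$ for $i\le J$ and $j\le3$, and a vertex $u\in V_1$. A *step via $c$* moves from the current vertex $v$ to the third vertex of the edge through $v$ and $c$.

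For $\sigma\in\{0,1\}^J$, define a walk from $u$ as follows. For $i=1,\dots,J$ in turn, write $e_i^{\sigma_i}=\{x_1,x_2,x_3\}$ with $x_j\in V_j$, and take six steps via
$$x_2,\quad c_{i,1},\quad x_3,\quad c_{i,2},\quad x_1,\quad c_{i,3}.$$
Each block of six steps starts and ends in $V_1$. Let $u_\sigma$ be the final vertex. Let $z_\sigma$ be the sum of the edges $e_i^{\sigma_i}$ and the edges of the even-numbered steps, minus the edges of the odd-numbered steps. Telescoping gives
$$\partial z_\sigma=1_{u_\sigma}-1_u+\sum_{i,j}1_{c_{i,j}}.$$

Call $\sigma$ *good* if:

- the $6J$ edges of its walk and the $2J$ edges $e_i^0,e_i^1$ are all distinct;
- none of these edges, except possibly the $e_i^0$, lies in $B$;
- no edge of an odd step contains any $c_{i,j}$.

Fix $\sigma$ and condition on the $e_i^1$. The vertices $y_0=u,y_1,\dots,y_{3J}$ reached after even numbers of steps are independent and uniform in their classes. The edge of the $h$th odd step is an injective function of $y_{h-1}$. The edge of the $h$th even step is a bijective function of $(y_{h-1},y_h)$. Each $c_{i,j}$ is uniform given any single $y_h$. Hence each forbidden coincidence involving the walk has probability at most $1/n$.

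Without the conditioning, each random edge is uniform either in $E$ or among the edges at a vertex of some $e_i$. So $\sigma$ is bad with probability $O(J^2/n+J/\lambda^2)<1/2$.

For some outcome, therefore, at least $2^{J-1}>n$ strings are good. Two of them, $\sigma$ and $\sigma'$, have the same endpoint. Put $z=z_\sigma-z_{\sigma'}$, so $\partial z=0$. By goodness, both $z_\sigma$ and $z_{\sigma'}$ have entries $0,\pm1$, and no edge is positive in one and negative in the other. Thus $z$ is a trade. It contains $e_i$ whenever $\sigma_i\ne\sigma'_i$. ∎

**Lemma 7.** *There are a set $Z$ with $|Z|\le\varepsilon n$ and narrow labellings $\theta_1,\dots,\theta_r$, with $r<D$, such that:*

(i) *for every $e\in E_Z$ and $B\subseteq E\setminus\{e\}$ with $|B|\le q$, some trade within $E_Z\setminus B$ contains $e$;*

(ii) *every narrow $\theta$ satisfies $\rho(\theta-\sum\sigma_i\theta_i)\le n/200$ for some $\sigma\in\{0,\pm1\}^r$;*

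(iii) *$w_{E(v)}(\theta_i)\le\lambda^{-2}$ for all $i$ and all $v\notin Z$.*

*Proof.* Start with $Z$ and the list of labellings both empty. Repeat the following steps while either applies.

- If (i) fails for $(e,B)$, add the vertices of $e$ to $Z$.
- If (ii) fails for $\theta$, append $\theta$ to the list. Add to $Z$ the at most $3\eta\lambda^2n$ vertices that violate (iii).

Narrow labellings stay narrow as $Z$ grows. Halt early if there have been $\lambda^3q$ steps of the first kind or $D$ of the second. Up to that point,
$$|Z|\le3\lambda^3q+3D\eta\lambda^2n\le\varepsilon n.$$
It suffices to show that the process cannot halt early.

If there are $D$ steps of the second kind, apply Lemma 4(c). The last labelling with a nonzero coefficient already satisfied (ii) when it was appended, a contradiction.

Suppose there are $\lambda^3q$ steps of the first kind. Their edges are distinct. Choose $J$ of their pairs $(e_i,B_i)$ at random. The expected number of incidences $e_j\in B_i$ is $O(J^2/\lambda^3)<1$, so we can choose them with no such incidence.

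Apply Lemma 6 to $\bigcup B_i\cup(E\setminus E_Z)$, using the final $Z$. This set has maximum degree at most $Jq+\varepsilon n\le n/\lambda^2$. Among the $e_i$ contained in the resulting trade, take the one treated earliest. The trade avoids its set $B_i$, and lies within $E_Z$ as it was just before that step. This contradicts the choice of $(e_i,B_i)$. ∎

Fix these objects and put $E'=E_Z$. From now on, functions on edges are restricted to $E'$. Define
$$\mathcal U=\{\phi^*:\phi\in\mathbb R^V\},\qquad\mathcal W=\mathcal U+\operatorname{span}(\Delta_{\theta_1},\dots,\Delta_{\theta_r}).$$
Then $\dim(\mathcal W/\mathcal U)<D$.

## 5. A fractional transversal satisfying the congruences

**Lemma 8.** *For every narrow $\theta$, both $\Delta_\theta$ and $f_\theta$ lie in $\mathcal W$. Moreover, there is $x^0\in\mathbb R^{E'}$ with*
$$\partial x^0=\mathbf 1,\qquad\frac1{3n}\le x^0(e)\le\frac8{5n}\quad(e\in E'),$$
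*such that, for every narrow $\theta$, the number $\langle f_\theta,x^0\rangle$ is the element of $\frac12\mathbb Z$ nearest to $\Sigma\theta$.*

*Proof.* Let $\theta$ be narrow. At most $q$ edges have $|\Delta_\theta|>\eta n/q$. By Lemma 7(i), each $e\in E'$ lies in a trade $z$ whose other edges avoid this set. Since $\langle\theta^*,z\rangle=0$, we get
$$|\Delta_\theta|_\infty\le\ell\eta n/q=O(\lambda^{-9}).$$

By Lemmas 7(ii) and 4(a), some $\theta-\sum\sigma_i\theta_i$ differs from a trivial labelling by a vector $\phi$ with $|\phi|_1=O(D\eta)$. Hence
$$\Delta_\theta=\sum_i\sigma_i\Delta_{\theta_i}+\phi^*,\tag{3}$$
because the two sides agree modulo 1 and are both $o(1)$. This proves the first assertion.

For an edge $e$, Pula's weight [12] is
$$y_e=\sum_{v\in e}1_{E(v)}-n1_e.$$
It satisfies $\partial y_e=2\cdot\mathbf 1$. Let $T$ be the set of edges disjoint from $Z$ with $n\sum_i|\Delta_{\theta_i}(e)|\le1/10$. By Lemma 7(iii), each $v\notin Z$ has
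$$\deg_T(v)\ge n-|Z|-10Dn/\lambda^2=(1-o(1))n.$$
In particular, $|T|=(1-o(1))n^2$. Put $x^0=(2|T|)^{-1}\sum_{e\in T}y_e$, so that
$$x^0(e)=\frac{\sum_{v\in e}\deg_T(v)-n1_T(e)}{2|T|}.$$
The numerator vanishes off $E'$. On $E'$ it lies between $(1-o(1))n$ and $3n$, which gives the stated bounds.

For $e\in T$ and narrow $\theta$, equation (3) gives
$$|\langle\Delta_\theta,y_e\rangle|\le3D\lambda^{-2}+\tfrac1{10}+2|\phi|_1<\tfrac14.$$
The integer $\langle f_\theta,y_e\rangle=2\Sigma\theta-\langle\Delta_\theta,y_e\rangle$ is therefore the integer nearest to $2\Sigma\theta$. Averaging over $T$ completes the proof. ∎

Together with Lemma 5, this shows that under the hypotheses of Theorem 1,
$$k_i\langle f_\theta,x^0\rangle\in\mathbb Z\qquad\text{for every }i\text{ and every narrow }\theta.\tag{4}$$

## 6. A sparse template

### Costs of edges

We first assign to each edge a cost, which will control the trades that we reserve through it.

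For $e\in E'$, say that $B\subseteq E\setminus\{e\}$ *blocks* $e$ if $\deg_B(v)\le q$ for each $v\in e$, and $B$ meets every trade within $E'$ that contains $e$. Let $\beta(e)$ be the minimum of $qn$ and the sizes of all sets blocking $e$. By Lemma 7(i), $\beta(e)\ge q$.

**Lemma 9.** $\sum_{e\in E'}1/\beta(e)=\tilde O(1)$.

*Proof.* Fix $b$ with $q\le b\le qn$, and let $F=\{e:\beta(e)<b\}$. We claim that $|F|\le\lambda^6b$.

Suppose not. Fix a blocking set of size less than $b$ for each member of $F$. Choose distinct random $e_1,\dots,e_J\in F$, with blocking sets $B_i$. For $i\ne j$,
$$\mathbb P(e_j\in B_i)=O(\lambda^{-6}),\qquad\mathbb E\sum_{v\in e_j}\deg_{B_i}(v)\le\frac{3bn}{|F|-1}=O(n\lambda^{-6}).$$
So for some choice no $e_j$ lies in any $B_i$, and these degree sums, over all $i\ne j$, total at most $n/\lambda^3$.

The set $\bigcup B_i\cup(E\setminus E')$ has size at most $Jqn+\varepsilon^2n^2$. Its degree at each vertex of each $e_i$ is at most $q+n/\lambda^3+\varepsilon n$. By Lemma 6, some trade avoids this set and contains an $e_i$. This contradiction proves the claim.

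Summing over dyadic ranges of $\beta$ now bounds the required sum by $O(\lambda^7)+n/q$. ∎

Apply Auerbach's lemma to $\mathcal W/\mathcal U$, with the quotient of the norm $|\cdot|_{E'}$. We obtain fewer than $D$ functions $g_i$, each with $|g_i|_{E'}=1$, such that every $g\in\mathcal W$ has the form
$$g=\sum_i\alpha_ig_i+\phi^*,\qquad|\alpha_i|\le|g|_{E'}.$$
By linearising Lemma 4(a), we can take $|\phi|_1=O(D|g|_{E'}/n)$.

Put $\omega(e)=\sum_i|g_i(e)|$, and extend weights additively to sets. Then $\omega(E')\le D$, and
$$|g|_U\le\Big(\omega(U)+\frac{O(D)\deg U}{n}\Big)|g|_{E'}\qquad(g\in\mathcal W,\ U\subseteq E').\tag{5}$$

Define the *cost* of $e\in E'$ by
$$\kappa(e)=\frac{4D}{\beta(e)}+\frac4q\sum_{v\in e}\omega(E'\cap E(v)).$$
By Markov's inequality, the set $\Omega_e=\{e':\omega(e')>\kappa(e)\}$ satisfies
$$|\Omega_e|\le\beta(e)/4,\qquad\deg_{\Omega_e}(v)\le q/4\quad(v\in e).\tag{6}$$
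Also $\kappa(E')=\tilde O(1)$ by Lemma 9, and $\kappa(e)\le16D/q=\tilde O(1/n)$ for every $e$.

Call $H\subseteq E'$ *light* if $\deg H=\tilde O(1)$ and $\kappa(H)=\tilde O(1/n)$. Greedily partition $E'$ into at most $3n$ matchings. Run through each matching, starting a new piece whenever the cost of the current piece exceeds $\kappa(E')/n$. This partitions $E'$ into at most $4n$ light matchings, which we call *layers*.

### Choosing the template

**Lemma 10.** *There is a light set $H_0$ such that, for every labelling $\theta$:*

(a) *if $\rho(\theta)\le n/200$, then $\rho(\theta)=O(w_{H_0}(\theta))$;*

(b) *if $w_{H_0}(\theta)\le\varepsilon n$, then $w_{E'}(\theta)\le n^2/\lambda^4$.*

*Proof.* Put $d=\lambda^{20}$, and include each edge of $E'$ independently with probability $d/n$. By the Chernoff and Markov inequalities, $H_0$ is light with probability at least $1/2$. Set
$$X_R=\sup_{|\phi|_1\le R}\Big|w_{H_0}(\phi)-\frac dnw_{E'}(\phi)\Big|.$$
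Apply symmetrisation and contraction to the function $\|\cdot\|$, and then Bernstein's inequality. This gives
$$\mathbb EX_R\le4R\,\mathbb E\max_v\Big|\sum_{e\in H_0\cap E(v)}\sigma_e\Big|=O(R\sqrt{d\lambda}).$$

Since $\lambda\sqrt{d\lambda}=o(\varepsilon d)$, with probability $1-o(1)$ we have $X_R\le\varepsilon dR/2$ for every power of two $R\in[1/2,3n]$. Both functions $w$ are homogeneous on the ball $|\phi|_1\le1/2$. Consequently every $\theta$ satisfies
$$\frac{w_{E'}(\theta)}n\le\frac{w_{H_0}(\theta)}d+\varepsilon\rho(\theta).$$
Now (a) follows from Lemma 4(a), and (b) follows from $\rho\le3n/2$. ∎

**Lemma 11.** *There are a light set $H\supseteq H_0$ and a subspace $\mathcal Y\subseteq\mathcal W$ of dimension less than $D$ such that:*

(a) *every $\theta$ with $w_H(\theta)\le\eta/\lambda^2$ is narrow;*

(b) *every $g\in\mathcal W$ can be written $g=h+\phi^*$ with $h\in\mathcal Y$ and $|h|_\infty+|\phi|_1=\tilde O(|g|_H)$.*

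*Proof.* Start with $H=H_0$. We will add at most $3D$ layers. Both properties persist when $H$ grows.

Whenever a labelling $\psi$ violates (a), we have $w_{E'}(\psi)>\eta n$, so we can add a layer $M$ with $w_M(\psi)>\eta/4$. Suppose this happens $D$ times, with labellings $\psi_i$ and layers $M_i$. By Lemmas 10(b), 4(c) and 10(a), some nonempty signed sum $\psi=\sum\sigma_i\psi_i$ has $\rho(\psi)=O(D\eta/\lambda^2)$.

Let $i$ be the first index with $\sigma_i\ne0$. Every later $\psi_j$ has $w_{M_i}(\psi_j)\le\eta/\lambda^2$. Since $M_i$ is a matching, $w_{M_i}(\psi)\le\rho(\psi)$. Hence $w_{M_i}(\psi_i)=O(\eta/\lambda)$, a contradiction. So (a) holds after fewer than $D$ additions.

For (b), linearise Lemma 10(a): every $g\in\mathcal U$ equals some $\phi^*$ with $|\phi|_1=O(|g|_{H_0})$. In particular, the functions in $\mathcal W$ that vanish on $H$ form a space of dimension less than $D$. After adding fewer than $D$ layers, $|\cdot|_H$ is therefore a norm on $\mathcal W$.

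Take unit representatives $h_i$ of an Auerbach basis of $\mathcal W/\mathcal U$ for this norm, and let $\mathcal Y$ be their span. Every $g\in\mathcal W$ then equals $h+\phi^*$ with $h\in\mathcal Y$ and $|\phi|_1=O(D|g|_H)$.

Finally, choose $\dim\mathcal Y$ edges $e_j\in E'$ maximising $|\det(h_i(e_j))|$, and add their layers to $H$. By Cramer's rule,
$$|h|_\infty\le\sum_j|h(e_j)|\le D(|g|_H+|\phi|_1).\qquad∎$$

## 7. Small integer solutions on the template

Håstad's bound loses a power of the dimension, which we cannot afford. The next lemma avoids this loss when the dual lattice has few short vectors.

**Lemma 12.** *Let $\Lambda$ be a lattice in a normed space $X$ of dimension $N$, and let $K\ge\log(2N)$ be a positive integer. Suppose that, for every $R\ge1$, at most $2^{KR}$ vectors of $\Lambda^*$ have dual norm at most $R$. If $x\in X$ satisfies $\|\xi(x)\|\le K|\xi|$ for all $\xi\in\Lambda^*$, then $\operatorname{dist}(x,\Lambda)=O(K^5)$.*

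*Proof.* Put $\delta=1/(2K+2)$ and $Y_0=\{0\}\subseteq X^*$. As long as possible, choose $\xi_j\in\Lambda^*$ with $0<\operatorname{dist}(\xi_j,Y_{j-1})\le\delta$, and put $Y_j=Y_{j-1}+\mathbb R\xi_j$. Rounding the coefficients one at a time, starting from the last, shows that every point of $Y_j$ is within $j\delta/2$ of $\Lambda^*\cap Y_j$.

Suppose we reach $j=K+1$. Then the ball of radius $1/2$ in $Y_j$ is covered by balls of radius $1/4$ centred at lattice points of norm at most 1. By volume, there are at least $2^{K+1}$ such points, contrary to the hypothesis. So the process stops at a space $Y$ of dimension at most $K$.

The lattice $\Lambda_0=\Lambda\cap Y^\perp$ spans $Y^\perp$, and its dual is the image of $\Lambda^*$ in $X^*/Y$. Every nonzero vector of this image has norm greater than $\delta$. Every vector of norm at most $R$ lifts to a vector of $\Lambda^*$ of norm at most $R+1$. Thus, for *all* $R>0$, at most $2^{K'R}$ vectors of $\Lambda_0^*$ have norm at most $R$, where $K'=K(1+1/\delta)=O(K^2)$.

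Let $\mu$ be the covering radius of $\Lambda_0$. If $\mu>0$, take $j$ and $Q$ from the subspace flatness theorem. By Bourgain–Milman, $RQ^\circ$ has volume greater than $4^j$ for some $R=O(jK^3/\mu)$. It therefore contains at least $2^j$ integer points. These give distinct vectors of $\Lambda_0^*$ of norm at most $R$. Hence $j\le K'R$, and so $\mu=O(K^5)$.

The image of $\Lambda$ in $X/Y^\perp$ has dimension at most $K$, and its dual is $\Lambda^*\cap Y$. By Håstad's theorem, $x$ is within $O(K^{7/2})$ of $\Lambda+Y^\perp$. Adding $\mu$ proves the lemma. ∎

**Lemma 13.** *For every constant $A$ there is a constant $A'$ with the following property. If $b\in\mathbb Z^V$ satisfies*
$$\|\langle\theta,b\rangle\|\le\lambda^Aw_H(\theta)\qquad\text{for every labelling }\theta,$$
*then $b=\partial y$ for some $y\in\mathbb Z^H$ with $|y|_\infty\le\lambda^{A'}$.*

*Proof.* In this proof implied constants may depend on $A$.

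The number $\langle\theta,b\rangle$ is an integer whenever $\theta^*$ is integral on $H$. By lattice duality, $b=\partial y_0$ for some $y_0\in\mathbb Z^H$. Applying the hypothesis to small multiples of $\theta$ gives $|\langle\theta,b\rangle|\le\lambda^A|\theta^*|_H$. By Hahn–Banach, $b=\partial u$ for some $u\in\mathbb R^H$ with $|u|_\infty\le\lambda^A$.

Let $X=\{x\in\mathbb R^H:\partial x=0\}$, with the supremum norm, and let $\Lambda=X\cap\mathbb Z^H$. It suffices to find $z\in\Lambda$ within $\tilde O(1)$ of $u-y_0$, since then $y=y_0+z$ works. We check the hypotheses of Lemma 12 with $K=\tilde O(1)$.

Since $\mathbb Z^H/\Lambda$ is torsion-free, every $\xi\in\Lambda^*$ is represented by some $f\in\mathbb Z^H$. Its dual norm is $\min_\theta|f-\theta^*|_H$. For each $\xi$, fix such an $f$ and a minimiser $\theta$. Then $w_H(\theta)\le|\xi|$, and modulo 1,
$$\xi(u-y_0)\equiv\langle f,u\rangle=\langle\theta,b\rangle+\langle f-\theta^*,u\rangle.$$
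Therefore $\|\xi(u-y_0)\|\le2\lambda^A|\xi|$.

It remains to count the $\xi$ with $|\xi|\le R$, where $R\ge1$. We claim that we can choose at most $2n^2$ of them as centres, so that each $\xi$ has a centre $\xi_0$ with $\rho(\theta-\theta_0)=\tilde O(R)$. If $R>\varepsilon n$, any single centre works. Otherwise, take a maximal family whose labellings are at pairwise $\rho$-distance greater than $n/200$. Lemmas 10(b) and 4(b) bound its size, and Lemma 10(a) gives the distance bound.

Write $\theta-\theta_0=\psi+\phi$, with $\psi$ trivial and $|\phi|_1=\tilde O(R)$. The integer vector $f-f_0-\psi^*$ on $H$ represents $\xi-\xi_0$. Its $\ell^1$-norm is at most $2R+(\deg H)|\phi|_1=\tilde O(R)$. So the number of possible $\xi$ is at most
$$2n^2(2|H|+1)^{\tilde O(R)}=2^{\tilde O(R)}.\qquad∎$$

We can now correct any good rounding of a suitable fractional plex.

**Lemma 14.** *There is a positive integer $s=\tilde O(1)$ with the following property. Let $k$ be one of the $k_i$ in Theorem 1. Suppose $x\in\mathbb R^{E'}$ and $P\subseteq E'$ satisfy*
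$$\langle g,x\rangle=k\langle g,x^0\rangle\qquad(g\in\mathcal W),\tag{7}$$
$$|\partial(x-1_P)|_\infty\le12,\qquad|\langle h,x-1_P\rangle|\le4D|h|_\infty\quad(h\in\mathcal Y).\tag{8}$$
*Then $k\mathbf 1-\partial1_P=\partial y$ for some $y\in\mathbb Z^H$ with $|y|_\infty\le s$.*

*Proof.* Since $\mathcal U\subseteq\mathcal W$, equation (7) gives $\partial x=k\mathbf 1$. We apply Lemma 13 to $b=\partial(x-1_P)$.

Its hypothesis is immediate when $w_H(\theta)>\eta/\lambda^2$. Otherwise $\theta$ is narrow by Lemma 11(a). We have
$$\langle\theta,b\rangle=\langle f_\theta,x\rangle-\langle f_\theta,1_P\rangle+\langle\Delta_\theta,x-1_P\rangle.$$
The first term is an integer by Lemma 8, (7) and (4). The second is also an integer. Write $\Delta_\theta=h+\phi^*$ as in Lemma 11(b). By (8), the third term has absolute value at most
$$4D|h|_\infty+12|\phi|_1=\tilde O(w_H(\theta)).\qquad∎$$

## 8. Proof of Theorem 1

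Note that $t\le n/(\log n)^C$.

### Step 1: reserving switches

Let $z$ be a trade within $E'$ that contains $e$, with its sign chosen so that $z(e)=-1$. Write $z+1_e=1_{A^+}-1_{A^-}$ with $A^+$ and $A^-$ disjoint. We call $(A^+,A^-)$ a *switch for $e$*. Replacing $A^-$ by $A^+$ changes the degrees by $\partial1_e$, without using $e$ itself.

For each $e\in H$ and $i\le t$, we will choose $2s$ switches for $e$. All switches will be edge-disjoint. The set $U_i$ of edges in the switches with index $i$ will satisfy
$$\deg U_i=\tilde O(1),\qquad\omega(U_i)=\tilde O(1/n).\tag{9}$$

List $H$ as $e_1,e_2,\dots$ in increasing order of $\beta$. Since $j/\beta(e_j)\le\kappa(H)$, we have $\beta(e_j)\ge jn/K_1$ for some $K_1=\tilde O(1)$. Choose $M=\tilde O(1)$ with
$$M\ge24s\ell\max(K_1,|H|/q).$$

Choose the switches one at a time, treating the $e_j$ in order. When choosing a switch for $e=e_j$ with index $i$, call a vertex outside $e$ *full* if its current degree in $U_i$ is at least $M$. There are at most $6s\ell j/M$ full vertices. We always avoid them, so all degrees in $U_i$ stay at most
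$$M'=M+\ell+2s\ell\deg H.$$

Forbid the following edges, apart from $e$ itself.

1. The edges of $\Omega_e$.
2. The edges containing a full vertex. There are at most $6s\ell jn/M$ of them, and at most $6s\ell|H|/M$ at each vertex of $e$.
3. The edges of all earlier switches. There are at most $2s\ell jt$ of them, and at most $tM'$ at each vertex.

Each of these three sets has size at most $\beta(e)/4$ and degree at most $q/4$ at the vertices of $e$. For the first this is (6). For the second it follows from the choice of $M$. For the third it holds when $C$ is large.

By the definition of $\beta(e)$, some trade within $E'$ contains $e$ and avoids all forbidden edges. So the construction can be completed. Avoiding the sets $\Omega_e$ gives $\omega(U_i)\le2s\ell\kappa(H)$, which proves (9).

For each $e\in H$, take $A^+$ from $s$ of its switches with index $i$, and $A^-$ from the other $s$. Let $B_i\subseteq U_i$ be the union of these sets. By flipping switches, for every $y\in\mathbb Z^H$ with $|y|_\infty\le s$ we can find $B_i'\subseteq U_i$ with
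$$\partial1_{B_i'}=\partial1_{B_i}+\partial y.\tag{10}$$

### Step 2: extending to fractional plexes

Put $U=\bigcup U_i$ and $E''=E'\setminus U$. By (5) and (9), there is $K_2=\tilde O(1)$ with
$$|g|_{U_i}\le\frac{K_2}n|g|_{E'}\qquad(g\in\mathcal W).$$
For large $C$, both $tK_2/n$ and $K_2/k_i$ are $o(1)$. In particular, $|g|_{E''}\ge\frac12|g|_{E'}$ for $g\in\mathcal W$.

Let $v_i=1_{B_i}-k_ix^01_U$, where the last product is pointwise. For $g\in\mathcal W$,
$$|\langle g,v_i\rangle|\le\Big(\frac{K_2}n+\frac{2k_i}n\cdot\frac{tK_2}n\Big)|g|_{E'}=o(k_i/n)\,|g|_{E''}.$$
By Hahn–Banach, there is a vector $u_i$ supported on $E''$, with $|u_i|_\infty=o(k_i/n)$, such that $\langle g,u_i\rangle=\langle g,v_i\rangle$ for all $g\in\mathcal W$. Define
$$x_i=k_ix^0+v_i-u_i.$$

Then $x_i$ satisfies (7) with $k=k_i$. It equals $1_{B_i}$ on $U$. By Lemma 8, its values on $E''$ lie in $[0,2k_i/n]$. Since $\sum k_i\le n/2$ and the $B_i$ are disjoint, we have $\sum_ix_i(e)\le1$ for every edge.

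### Step 3: rounding

Add a slack variable $1-\sum_ix_i(e)$ for each edge. Call a variable *floating* if it lies strictly between 0 and 1. While there are $F>0$ floating variables, we change only these variables and keep the following quantities fixed.

- The sum of the variables of each edge that has a floating variable. Such an edge has at least two, so this gives at most $F/2$ equations.
- The value $\partial x_i(v)$, whenever it involves more than 12 floating variables. This gives at most $3F/13$ equations.
- The values $\langle h,x_i\rangle$ for $h\in\mathcal Y$, whenever $x_i$ has at least $4D$ floating variables. This gives at most $F/4$ independent equations.

There are fewer than $F$ equations. So we can move in a nonzero direction until another variable reaches 0 or 1.

At the end we have pairwise disjoint sets $Q_1,\dots,Q_t\subseteq E'$ with $Q_i\cap U=B_i$. A degree is released only when at most 12 of its variables float. The values $\langle h,x_i\rangle$ are released only when fewer than $4D$ variables of $x_i$ float. Each variable subsequently moves by at most 1. Hence the original $x_i$ and the set $Q_i$ satisfy (8).

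### Step 4: correcting the errors

Lemma 14 gives $y_i\in\mathbb Z^H$ with $|y_i|_\infty\le s$ and $\partial y_i=k_i\mathbf 1-\partial1_{Q_i}$. Take the corresponding $B_i'$ from (10), and put
$$P_i=(Q_i\setminus B_i)\cup B_i'.$$
Then $\partial1_{P_i}=k_i\mathbf 1$. The sets $P_i$ are pairwise disjoint, because the $Q_i$ are disjoint and only $P_i$ uses edges of $U_i$. This proves Theorem 1. ∎

## 9. Proof of Theorem 3

**Squares with no odd plex.** A square of step type consists of $4^a$ independently chosen Latin subsquares of order $m$. As observed in [4], this gives the lower bound $\mathcal L(m)^{4^a}$.

By Theorem 1, every large square with no odd plex is nearly of step type. There are $e^{o(n^2)}$ ways to choose the three permutations, the cells violating (1), and the symbols in those cells. What remains of each $m\times m$ block is a partial Latin square with prescribed filled cells and a prescribed set of $m$ symbols.

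Suppose $m\le\log n$. The blocks containing an exceptional cell cover at most $n^2/(\log n)^8$ cells, and so contribute a factor $e^{o(n^2)}$. Every other block has at most $\mathcal L(m)$ fillings.

Suppose $m>\log n$. Fill each block row by row, extending each partial row to a permutation by allowing any symbol in its empty cells. Bregman's permanent bound [9] shows that a block with $x$ empty cells has at most
$$m^x\prod_{r=1}^m(r!)^{m/r}=m^x\mathcal L(m)e^{o(m^2)}$$
fillings. The equality uses the standard estimate $\mathcal L(m)=((1+o(1))m/e^2)^{m^2}$, also in [9]. Multiplying over the blocks proves the upper bound.

**Squares with no transversal.** In the addition table of $\mathbb Z_n$, take $j=\lceil n/6\rceil-1$ disjoint triples of consecutive rows. For the triple starting at row $r$, join each column $c$ to the symbols $r+c$, $r+c+1$ and $r+c+2$.

This 3-regular bipartite graph has at least $2^{n/2}$ perfect matchings: for each even $c$, the columns $c,c+1$ can take the symbols $r+c+1,r+c+2$ in either order. By König's theorem, each perfect matching extends to a 1-factorisation. So the three rows can be refilled in at least $2^{n/2}$ ways. Doing this independently for each triple gives at least $2^{jn/2}\ge2^{n^2/12-n/2}$ Latin squares.

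In a transversal, the sum of (symbol $-$ row $-$ column) is $n/2$ modulo $n$. This is the Delta lemma [4, 14]. Here each triple of rows contributes a residue in $[-3,3]$, and every other row contributes zero. Since $3j<n/2$, none of these squares has a transversal. ∎

## References

1. J. Beck and T. Fiala, "Integer-making" theorems, *Discrete Appl. Math.* 3 (1981), 1–8.
2. J. Bourgain and V. D. Milman, New volume ratio properties for convex symmetric bodies in $\mathbb R^n$, *Invent. Math.* 88 (1987), 319–340.
3. C. Bowtell and R. Montgomery, Almost every Latin square has a decomposition into transversals, arXiv:2501.05438.
4. N. J. Cavenagh and I. M. Wanless, Latin squares with no transversals, *Electron. J. Combin.* 24(2) (2017), P2.45.
5. J. Egan and I. M. Wanless, Latin squares with no small odd plexes, *J. Combin. Des.* 16 (2008), 477–492.
6. J. Håstad, Dual vectors and lower bounds for the nearest lattice point problem, *Combinatorica* 8 (1988), 75–81.
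7. G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, *Geom. Funct. Anal.* 27 (2017), 919–972.
8. M. Ledoux and M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
9. J. H. van Lint and R. M. Wilson, *A Course in Combinatorics*, 2nd ed., Cambridge University Press, 2001, Chapters 11 and 17.
10. E. Maillet, Sur les carrés latins d'Euler, *C. R. Assoc. France Av. Sci.* 23 (1894), 244–252.
11. R. Montgomery, A proof of the Ryser–Brualdi–Stein conjecture for large even $n$, arXiv:2310.19779.
12. K. Pula, A generalization of plexes of Latin squares, arXiv:1008.0176.
13. V. Reis and T. Rothvoss, The subspace flatness conjecture and faster integer programming, *Proc. FOCS* 2023; arXiv:2303.14605.
14. I. M. Wanless, Transversals in Latin squares: a survey, in *Surveys in Combinatorics 2011*, Cambridge University Press, 403–437.
15. I. M. Wanless, A generalisation of transversals for Latin squares, *Electron. J. Combin.* 9 (2002), R12.
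16. I. M. Wanless, Transversals in Latin squares, *Quasigroups Related Systems* 15 (2007); arXiv:0903.5142.
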